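\documentclass[11pt]{article}
\usepackage[a4paper, margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}}

\begin{document}
\title{Spherical restriction, projections and incidence bounds over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $q$ be an odd prime power and let $S\subset\F_q^d$ be a sphere of nonzero radius. We prove that the extension operator of $S$ is bounded from $L^2$ to $L^{(2d+4)/d}$, uniformly in $q$, whenever $S$ contains no affine subspace of dimension $(d-1)/2$. For even $d$ the hypothesis always holds and the exponent is sharp. This settles the $L^2$ spherical restriction conjecture in every even dimension; the cases $d=2,4$ were known. The main tool is an incidence bound for points on one quadric and hyperplanes tangent to another. It saves a factor $q^{1/2}$ over the usual spectral bound, and it is deduced from Drinfeld's theorem on the Ramanujan conjecture. We derive exceptional set estimates for orthogonal projections and for distance maps that go beyond Plancherel's identity. We also show that $N\le p^{7/8}$ points of $\F_p^2$ determine at least $N^{5/7-o(1)}$ dot products, unless all of these vanish.
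\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about exceptional sets of projections over a finite field $\F_q$ of odd order, and about the Fourier estimates that control them. For $E\subset\F_q^d$ and a linear hyperplane $V$, let $\pi^V(E)$ be the image of $E$ in $\F_q^d/V$, and put
\[
T_s(E):=\{V:\ |\pi^V(E)|\le q^s\}.
\]
The basic estimate is a consequence of Plancherel's identity.\footnote{We write $X\ll Y$ if $X\le CY$ with $C$ absolute. In particular, $C$ does not depend on $q$ or $d$. The symbol $\lesssim$ also hides a power of $\log|E|$. Norms of functions are taken with respect to counting measure unless another measure is named.}

\begin{theorem}[Chen, \cite{Chen}]\label{thm:chen}
If $|E|=q^a$ and $q^s\le q/2$, then $|T_s(E)|\ll q^{d-1+s-a}$.
\end{theorem}

For small sets in the plane over a prime field, Lund, Pham and Vinh \cite{LPV} improved Chen's estimates by an incidence argument. The conjecture that motivated them now follows from the sharp Szemer\'edi--Trotter theorem of Lewko \cite{Lewko} and of Miao and Xie \cite{MX}. Two problems around \cite{LPV} are not resolved by that theorem. The first concerns higher dimensions. There Chen's bounds are sharp for general sets \cite{Ham}, and one wants to know how much is gained when the set, or the family of fibres, is curved. The second is the dot-product conjecture discussed in \cite{LPV}.

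The first problem leads to restriction theory. Let $Q$ be a nondegenerate quadratic form on $\F_q^d$, $d\ge2$, and let $B$ be the symmetric bilinear form with $B(x,x)=Q(x)$. Fix a nontrivial additive character $\chi$. For $j\ne0$, let $\sigma$ be the uniform probability measure on the sphere
\[
S=S_j:=\{\xi\in\F_q^d:\ Q(\xi)=j\},
\]
and define
\[
(fd\sigma)^\vee(x):=\frac1{|S|}\sum_{\xi\in S}f(\xi)\chi(B(x,\xi)).
\]
Following Mockenhaupt and Tao \cite{MT}, let $R_S^*(2\to r)$ be the best constant in the inequality $\|(fd\sigma)^\vee\|_r\le R_S^*(2\to r)\|f\|_{L^2(\sigma)}$.

\begin{theorem}[Iosevich--Koh, \cite{IK}]\label{thm:IK}
We have $R_S^*(2\to r)\ll1$ for $r\ge(2d+2)/(d-1)$. If $d=2$, the same holds for $r\ge4$.
\end{theorem}

The first exponent is that of Stein and Tomas. If $S$ contains an affine subspace of dimension $k$, testing on its indicator function shows that $r\ge 2(d-k)/(d-1-k)$ is necessary. So Theorem \ref{thm:IK} is sharp when $k=(d-1)/2$ occurs. For even $d$ the largest $k$ is $(d-2)/2$, which leads to the following conjecture (see \cite{KPV,PX}).

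\begin{conjecture}\label{conj}
If $d$ is even, then $R_S^*(2\to r)\ll_d1$ for all $r\ge(2d+4)/d$.
\end{conjecture}

The analogue for paraboloids in even dimensions $d\ge6$ is known \cite{IKL,LewkoII}. The proofs rely on the explicit Gaussian kernel of the paraboloid, which for a sphere is replaced by a Kloosterman sum. Pham and Xue \cite{PX} recently proved Conjecture \ref{conj} for $d=4$. To our knowledge, Theorem \ref{thm:IK} was the best $L^2$ estimate in all other dimensions. We prove the conjecture, and we improve Theorem \ref{thm:IK} in odd dimensions whenever the subspace example allows it.

\begin{theorem}\label{thm:main}
Suppose that $S$ contains no affine subspace of dimension $(d-1)/2$, which is automatic for even $d$. Then
\[
R_S^*\Big(2\to\frac{2d+4}{d}\Big)\ll1.
\]
Moreover, for every $G\subset\F_q^d$ and every $f$,
\begin{equation}\label{eq:local}
\sum_{x\in G}|(fd\sigma)^\vee(x)|^2\ll\big(1+q^{-(d-2)/4}|G|^{1/2}\big)\|f\|_{L^2(\sigma)}^2 .
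\end{equation}
\end{theorem}

Plancherel's identity gives \eqref{eq:local} with the factor $q$ on the right. The gain for $|G|<q^{(d+2)/2}$ yields the following projection theorem.

\begin{theorem}\label{thm:proj}
Let $E\subset\F_q^d$ with $|E|=q^a$.
\begin{enumerate}
\item If $E$ lies on a sphere as in Theorem \ref{thm:main} and $q^s\le q/2$, then
\[
|T_s(E)|\ll q^{d-2+s-a}+q^{\frac{3d}{2}-2+2s-2a}.
\]
\item Let $d$ be even and $E$ arbitrary. The number of $y\in\F_q^d$ for which $\{Q(x-y):x\in E\}$ omits at least $\epsilon q$ nonzero values is
\[
\ll \epsilon^{-1}q^{d-a}+\epsilon^{-2}q^{\frac{3d}2+1-2a}.
\]
\end{enumerate}
\end{theorem}

Part 1 improves Theorem \ref{thm:chen} for $a>s+d/2-1$, and by a full factor $q$ for $a\ge s+d/2$. In part 2, Plancherel's identity gives only $\epsilon^{-1}q^{d+1-a}$, which corresponds to the pinned distance threshold $(d+1)/2$ of \cite{CEHIK}. Our bound shows that if $|E|/q^{d/2+1/3}\to\infty$, then almost every point of $E$ determines almost every distance. For other recent results on distances in even dimensions, see \cite{PX,PSX,PSTX}.

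Theorem \ref{thm:main} rests on a weighted form of the following incidence bound.

\begin{theorem}\label{thm:inc}
Let $d$ be even. Let $P$ be a set of points on a smooth quadric in $\mathbb{P}^d(\F_q)$, and let $H$ be a set of hyperplanes tangent to a second smooth quadric. Then
\[
\Big|I(P,H)-\frac{|P||H|}{q}\Big|\le 2q^{(d-2)/2}\sqrt{|P||H|}.
\]
\end{theorem}

For arbitrary points and hyperplanes, Vinh's bound \cite{Vinh} has $q^{(d-1)/2}$ in place of $2q^{(d-2)/2}$. Theorem \ref{thm:inc} makes no assumption on the relative position of the two quadrics. Its exponent is sharp: take $P$ to be a maximal linear subspace of a quadric, and $H$ the tangent hyperplanes at the points of $P$.

\paragraph{Main ideas of the proof of Theorem \ref{thm:main}.}
We bound the additive energy of a complex function $f$ on $S$. The known bounds \cite{KPV,PXodd} discard the phase of $f$, so their main term involves $\|f\|_1$. We need $\|\widehat f\|_\infty$ in its place. One application of Cauchy--Schwarz passes from pairs of frequencies to triples with a fixed sum, as in the study of Kac's walk \cite{Caputo}. For each value of the sum we meet an incidence problem between two quadrics. Vinh's bound would only recover the Stein--Tomas exponent, so the factor $q^{1/2}$ in Theorem \ref{thm:inc} is exactly what is needed. To gain it, we regard functions supported on the two quadrics as vectors fixed by two unipotent subgroups of $\SL_2(\F_q[t])$, acting through the Weil representation. These subgroups are the stabilizers of adjacent vertices of a tree, and the Ramanujan bound controls the angle between their fixed spaces. The use of two adjacent layers of this tree follows Morgenstern's construction of concentrators \cite{Mor2}.

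We turn to the second problem. It is conjectured in \cite{MPRRS} that $N\le p$ points of $\F_p^2$ determine $N^{1-o(1)}$ values of a nondegenerate bilinear form, unless all the values vanish. The record quoted in \cite{LPV} is the exponent $108/161$ of \cite{MPRRS}, which concerns skew-symmetric forms. For the dot product itself the known exponent is $2/3$, due to Rudnev \cite{Rudnev}; see the discussion in \cite{Kok}.

\begin{theorem}\label{thm:dot}
Let $p$ be an odd prime and $\omega$ a nondegenerate bilinear form on $\F_p^2$. If $E\subset\F_p^2$, $2\le|E|=N\le p$ and $\omega(E,E)\neq\{0\}$, then
\[
|\omega(E,E)|\gtrsim\min\{N^{5/7},(Np)^{1/3}\}.
\]
If $\omega$ is skew-symmetric, then $5/7$ can be replaced by $3/4$.
\end{theorem}

Thus the exponent $5/7$ holds for $N\le p^{7/8}$, and $3/4$ holds for $N\le p^{4/5}$. The proof is independent of the other results.

Two things remain open. For odd $d$, the subspace example for the spheres in Theorem \ref{thm:main} requires only $r\ge(2d+6)/(d+1)$, and we do not reach this exponent. Also, Theorem \ref{thm:dot} falls short of the conjectured exponent $1$.

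\section{Proof of the incidence theorem (Theorem \ref{thm:inc})}

\subsection{The angle between two unipotent subgroups}

Let $\mathcal O=\F_q[[1/t]]$. Let $\mathcal T$ be the $(q+1)$-regular tree whose vertices are the homothety classes of $\mathcal O$-lattices in $\F_q((1/t))^2$ (see \cite{Serre}). The group $\SL_2(\F_q[t])$ acts on $\mathcal T$ with finite stabilizers, and it preserves the two classes of the bipartition. For nonconstant $g\in\F_q[t]$, let $\Gamma(g)$ be the subgroup of matrices congruent to the identity modulo $g$. Give the $\Gamma(g)$-orbit of a vertex $v$ the mass $1/|\mathrm{Stab}_{\Gamma(g)}(v)|$. Summation over neighbours defines a self-adjoint operator $A$ on $L^2(\Gamma(g)\backslash\mathcal T)$. We use the following form of the Ramanujan conjecture over function fields.

\begin{theorem}[Drinfeld \cite{Dri}, Morgenstern \cite{Mor1}]\label{thm:ram}
On the orthogonal complement of the indicator functions of the two classes of vertices, $A$ has norm at most $2\sqrt q$.
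\end{theorem}

For $h\in\F_q[t]$, write $e_+(h)=\left(\begin{smallmatrix}1&h\\0&1\end{smallmatrix}\right)$ and $e_-(h)=\left(\begin{smallmatrix}1&0\\h&1\end{smallmatrix}\right)$. Let $\Gamma$ be the group of matrices in $\SL_2(\F_q[t])$ that are upper unitriangular modulo $t$. It contains
\[
U_0=\{e_+(c):c\in\F_q\}\qquad\text{and}\qquad U_1=\{e_-(ct):c\in\F_q\}.
\]
Hermitian inner products are denoted by $(\cdot,\cdot)$.

\begin{lemma}\label{lem:angle}
Let $\rho$ be a finite-dimensional unitary representation of $\Gamma$ that is trivial on $\Gamma(g)$ for some nonzero multiple $g$ of $t$. Suppose that $a$ is fixed by $U_0$, that $b$ is fixed by $U_1$, and that $a$ is orthogonal to all $\Gamma$-fixed vectors. Then $|(a,b)|\le2q^{-1/2}\|a\|\|b\|$.
\end{lemma}

\begin{proof}
Let $v_0,v_1,v_{-1}$ be the classes of $\mathcal O\oplus\mathcal O$, $\mathcal O\oplus t\mathcal O$ and $t\mathcal O\oplus\mathcal O$. Comparing degrees of matrix entries shows that their stabilizers in $\Gamma$ are $U_0$, $U_1$ and $\{e_+(h):\deg h\le1\}$. The neighbours of $v_0$ are $v_{-1}$ and the $q$ distinct vertices $\gamma v_1$, $\gamma\in U_0$. The vertex $v_{-1}$ is not in $\Gamma v_1$, because its stabilizer has order $q^2$.

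Define vector-valued functions on $\Gamma(g)\backslash\mathcal T$ by
\[
\Phi(\gamma v_0)=\rho(\gamma)a,\qquad\Psi(\gamma v_1)=\rho(\gamma)b\qquad(\gamma\in\Gamma),
\]
each being zero at all other vertices. Put $\iota=[\Gamma:\Gamma(g)]$. The orbits $\Gamma v_0$ and $\Gamma v_1$ each have total mass $\iota/q$, and $A\Psi(v_0)=\sum_{\gamma\in U_0}\rho(\gamma)b$. Therefore
\[
\|\Phi\|^2=\frac\iota q\|a\|^2,\qquad\|\Psi\|^2=\frac\iota q\|b\|^2,\qquad(\Phi,A\Psi)=\iota\,(a,b).
\]
The function $\Phi$ is supported on one class of vertices. It has mean zero, since the average of $\rho(\gamma)a$ over $\Gamma/\Gamma(g)$ vanishes. Theorem \ref{thm:ram}, applied to each coordinate of $\Phi$, gives $|(\Phi,A\Psi)|\le2\sqrt q\,\|\Phi\|\|\Psi\|$. This is the claim.
\end{proof}

\subsection{Functions supported on two cones}

Let $W$ be an $n$-dimensional space over $\F_q$ with a nondegenerate symmetric bilinear form $\langle\cdot,\cdot\rangle$, and let $\phi$ be an invertible self-adjoint operator on $W$. Put $\widehat a(Y)=\sum_Xa(X)\chi(\langle X,Y\rangle)$, and
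\begin{gather*}
\cC_1=\{X:\langle X,X\rangle=0\},\qquad\cC_2=\{Y:\langle\phi Y,Y\rangle=0\},\\
Z=\{X:\langle h(\phi)X,X\rangle=0\text{ for all }h\in\F_q[t]\}.
\end{gather*}
Let $\cI$ be the space of functions $a$ such that both $a$ and $\widehat a$ are supported in $Z$. We call $a$ \emph{homogeneous} if $a(\lambda X)=a(X)$ for all $\lambda\in\F_q^*$.

\begin{proposition}\label{prop:cones}
If $a$ is supported in $\cC_1$, $\widehat b$ is supported in $\cC_2$, and $a\perp\cI$, then
\[
|(a,b)|\le2q^{-1/2}\|a\|_2\|b\|_2.
\]
If $n$ is odd, then every homogeneous function is orthogonal to $\cI$.
\end{proposition}

\begin{proof}
Let $\SL_2(\F_q[t])$ act on $W\oplus W$, with $t$ acting as $\phi$. Since $\phi$ is self-adjoint, this action preserves the symplectic form $\langle X,Y'\rangle-\langle Y,X'\rangle$. Composing with the Weil representation of the symplectic group \cite{Ger}, we obtain a unitary representation $\rho$ on the functions on $W$. In the Schr\"odinger model,
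\begin{itemize}
\item $\rho(e_+(h))$ multiplies $a(X)$ by $\chi(\frac12\langle h(\phi)X,X\rangle)$;
\item $\rho(e_-(h))$ multiplies $\widehat a(Y)$ by $\chi(-\frac12\langle h(\phi)Y,Y\rangle)$;
\item for $\lambda\in\F_q^*$, $\rho(\mathrm{diag}(\lambda,\lambda^{-1}))$ sends $a(X)$ to $\eta(\lambda)^na(\lambda X)$, where $\eta$ is the quadratic character.
\end{itemize}
The representation is trivial on $\Gamma(g)$, where $g$ is $t$ times the characteristic polynomial of $\phi$.

The hypotheses on the supports say that $a$ is fixed by $U_0$ and $b$ by $U_1$. A $\Gamma$-fixed function is fixed by all $e_+(h)$ and all $e_-(th)$. Since $\phi$ is invertible, $\phi\,\F_q[\phi]=\F_q[\phi]$, so such a function lies in $\cI$. Lemma \ref{lem:angle} now gives the inequality.

A function $a_0\in\cI$ is fixed by all elementary matrices, and hence by $\mathrm{diag}(\lambda,\lambda^{-1})$. If $n$ is odd and $\lambda$ is not a square, this says that $a_0(\lambda X)=-a_0(X)$. So $a_0$ is orthogonal to every homogeneous function.
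\end{proof}

We pass between vectors and projective points as follows. Let $a$ and $c$ be functions, each supported on a set of pairwise nonproportional nonzero vectors. Let $\tilde a$ and $\tilde c$ be their homogeneous extensions, equal to zero off the nonzero multiples of these vectors. Then $\|\tilde a\|_2^2=(q-1)\|a\|_2^2$, and for any bilinear form $\beta$,
\begin{equation}\label{eq:lift}
\sum_{X,Y}\tilde a(X)\tilde c(Y)\chi(\beta(X,Y))=q(q-1)\sum_{X,Y}a(X)c(Y)\Big(1_{\beta(X,Y)=0}-\frac1q\Big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:inc}]
Take $n=d+1$, and let $\langle\cdot,\cdot\rangle$ define the first quadric. Identify $Y\in W$ with the hyperplane $\langle\cdot,Y\rangle=0$. The hyperplanes tangent to the second quadric then form a cone $\cC_2$, for a suitable $\phi$. Let $a$ and $c$ be the indicator functions of sets of representatives of $P$ and $H$, and put $b(X)=\sum_Y\tilde c(Y)\chi(-\langle X,Y\rangle)$. Then $\widehat b=q^n\tilde c$ and $\|b\|_2=q^{n/2}\|\tilde c\|_2$. By \eqref{eq:lift} and Proposition \ref{prop:cones},
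\[
q(q-1)\Big|I(P,H)-\frac{|P||H|}q\Big|=|(\tilde a,b)|\le2q^{d/2}(q-1)\sqrt{|P||H|}.\qedhere
\]
\end{proof}

The next lemma is the version that we apply. Cases (b) and (c) are needed only for spheres in odd dimensions. A nondegenerate form in even dimension $n$ is \emph{split} if it has a totally isotropic subspace of dimension $n/2$.

\begin{lemma}\label{lem:onesided}
Let $\psi$ be invertible and self-adjoint, and put $\beta(X,Y)=\langle\psi X,Y\rangle$. Assume one of the following:
\begin{enumerate}
\item[(a)] $n$ is odd;
\item[(b)] $\psi^2$ has an eigenvalue in $\overline{\F}_q$ of algebraic multiplicity one;
\item[(c)] $n$ is even, $\beta$ is not split, and $\psi\in\F_q[\psi^2]$.
\end{enumerate}
Then every homogeneous function $a$ supported in $\cC_1$ satisfies
\[
\sum_{X,Y}a(X)\overline{a(Y)}\chi(\beta(X,Y))\le2q^{(n-1)/2}\|a\|_2^2 .
\]
\end{lemma}

\begin{proof}
The sum is real because $a$ is even. It equals $q^{n/2}(\cF a,a)$, where $\cF$ is the unitary operator $\cF a(Y)=q^{-n/2}\widehat a(\psi Y)$. Take $\phi=\psi^{-2}$. Then $\widehat b$ is supported in $\cC_2$ if and only if $\cF b$ is supported in $\cC_1$. So Proposition \ref{prop:cones}, with $b=\cF^{-1}a_1$, gives
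\begin{equation}\label{eq:a1}
|(\cF a_1,a_1)|\le2q^{-1/2}\|a_1\|_2^2\qquad\text{if $a_1\perp\cI$ is supported in }\cC_1.
\end{equation}
This proves case (a). For the other cases, note that $\F_q[\phi]=\F_q[\psi^2]$ and $\psi Z=Z$. Hence $\cI$ consists of the functions $a_0$ such that $a_0$ and $\cF a_0$ are supported in $Z$.

In case (b), let $h_0$ be the minimal polynomial of the simple eigenvalue. The primary decomposition for $\psi^2$ gives $W=W_0\oplus W_1$ with $W_0=\ker h_0(\psi^2)$. The summands are orthogonal for both forms, and the projection onto $W_0$ lies in $\F_q[\psi^2]$. Any nonzero $X_0\in W_0$ generates $W_0$ over $\F_q[\psi^2]$, so it cannot be orthogonal to all $h(\psi^2)X_0$. It follows that $Z\subset W_1$. If $a_0\in\cI$, then $\cF a_0$ is supported in $W_1$ and invariant under translation by $W_0$, so it is zero. Thus $\cI=0$ and \eqref{eq:a1} applies to $a$.

In case (c), we have $\beta(X,X)=0$ on $Z$. Let $a_0\in\cI$ and $G(X)=q^{-n/2}\chi(-\beta(X,X)/2)$. Expanding $\beta(Y-X,Y-X)$ and using the supports of $a_0$ and $\cF a_0$, we get $a_0*G=\cF a_0$. The Gauss sum of a nonsplit form is $-q^{n/2}$, so completing the square gives
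\[
\cF(a_0*G)(Y)=-\chi(\beta(Y,Y)/2)\,\cF a_0(Y)=-\cF a_0(Y).
\]
Hence $\cF a_0=-a_0$. Now write $a=a_0+a_1$ with $a_0\in\cI$ and $a_1\perp\cI$. Both parts are supported in $\cC_1$, and $\cF a_1\perp\cI$ because $\cF$ is unitary. So $(\cF a,a)=-\|a_0\|_2^2+(\cF a_1,a_1)$, and \eqref{eq:a1} finishes the proof.
\end{proof}

\section{Proof of the restriction theorem (Theorem \ref{thm:main})}

In this section $S$ satisfies the hypothesis of Theorem \ref{thm:main}, and $\widehat f(x)=\sum_\xi f(\xi)\chi(B(x,\xi))$. If $d$ is odd and $z\in S$, then $Q$ is not split on $z^\perp$. Indeed, a totally isotropic subspace of $z^\perp$ of dimension $(d-1)/2$, translated by $z$, would lie in $S$. The form $Q(\xi)-jx_0^2$ on $\F_q^{d+1}$ is the orthogonal sum of $z^\perp$ and a hyperbolic plane, so it is not split either.

\subsection{Triples with a fixed sum}

\begin{lemma}\label{lem:triple}
Let $z\in\F_q^d$ and let $a$ be supported on $S$. If $z\in S$, assume that $Q(\xi-z)$ is zero on the whole support of $a$, or nonzero on the whole support. Then
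\[
\Sigma:=\sum_{\xi,\xi'}a(\xi)\overline{a(\xi')}\Big(1_S(z-\xi-\xi')-\frac1q\Big)\le2q^{(d-2)/2}\|a\|_2^2 .
\]
\end{lemma}

\begin{proof}
For $\xi,\xi'\in S$ we have
\begin{equation}\label{eq:expand}
Q(z-\xi-\xi')-j=2B(\xi-z,\xi'-z)+j-Q(z).
\end{equation}

\emph{Case 1: $z\notin S$.} On $W=\F_q^d\times\F_q$ define
\[
\langle(\xi,x_0),(\xi',x_0')\rangle=B(\xi,\xi')-jx_0x_0',\qquad
\psi(\xi,x_0)=\Big(\xi-x_0z,\ \frac{2B(z,\xi)-(Q(z)+j)x_0}{2j}\Big).
\]
The form $\beta(X,X')=\langle\psi X,X'\rangle$ is symmetric, and \eqref{eq:expand} equals $2\beta((\xi,1),(\xi',1))$. The characteristic polynomial of $\psi$ is
\[
h(x)=(x-1)^{d-1}(x^2-\tau x-\tau),\qquad\tau=\frac{j-Q(z)}{2j}\ne0,
\]
so $\psi$ is invertible. We check that Lemma \ref{lem:onesided} applies.

If $d$ is even, then (a) holds. Let $d$ be odd. The roots of $x^2-\tau x-\tau$ have nonzero sum, and neither is $-1$. If they are distinct, then one of them differs from $1$, and its square is a simple eigenvalue of $\psi^2$. So (b) holds. Otherwise $\tau=-4$ and both roots are $-2$. Then $\det\psi=4$ is a square, so $\beta$ is not split. Write $h(x)=h_0(x^2)+xh_1(x^2)$. No two eigenvalues of $\psi$ add up to zero, so $h(-\psi)=-2\psi h_1(\psi^2)$ is invertible. Thus $\psi=-h_0(\psi^2)h_1(\psi^2)^{-1}\in\F_q[\psi^2]$, and (c) holds.

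The vectors $(\xi,1)$ with $\xi\in S$ lie in $\cC_1$ and are pairwise nonproportional. By \eqref{eq:lift} and Lemma \ref{lem:onesided}, $q(q-1)\Sigma\le2q^{d/2}(q-1)\|a\|_2^2$.

In the remaining cases $z\in S$. Regard $a$ as a function of $v=\xi-z$, which satisfies $Q(v)+2B(v,z)=0$. By \eqref{eq:expand}, the condition $z-\xi-\xi'\in S$ reads $B(v,v')=0$.

\emph{Case 2: $Q(v)\ne0$ on the support.} A nonzero multiple $\lambda v$ satisfies the same equation only for $\lambda=1$, so the vectors in the support are pairwise nonproportional. By \eqref{eq:lift} and Plancherel's identity, $q(q-1)\Sigma\le q^{d/2}(q-1)\|a\|_2^2$.

\emph{Case 3: $Q(v)=0$ on the support.} Then $a$ is supported on the null cone of the nondegenerate space $z^\perp$, which has dimension $d-1$. Let $a^\circ$ be the average of $a$ over dilations, so that $\|a^\circ\|_2\le\|a\|_2$. Since $1_{B=0}-q^{-1}=q^{-1}\sum_{\lambda\ne0}\chi(\lambda B)$,
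\[
\Sigma=\frac{q-1}{q}\sum_{v,v'}a^\circ(v)\overline{a^\circ(v')}\chi(B(v,v')).
\]
Apply Lemma \ref{lem:onesided} on $z^\perp$ with $\psi$ the identity, using (a) for even $d$ and (c) for odd $d$.
\end{proof}

\begin{proposition}\label{prop:energy}
Every complex function $f$ supported on $S$ satisfies
\[
\|f*f\|_2^2\le4q^{(d-2)/2}\|f\|_2^4+\frac2q\|\widehat f\|_\infty^2\|f\|_2^2 .
\]
\end{proposition}

\begin{proof}
Let $F$ be the restriction of $f*f$ either to $\{Q=0\}$ or to $\{Q\ne0\}$. Then
\[
\|F\|_2^2=(F,f*f)=\sum_{\zeta\in S}\overline{f(\zeta)}\sum_{\xi}F(\zeta+\xi)\overline{f(\xi)}.
\]
By the Cauchy--Schwarz inequality,
\[
\|F\|_2^4\le\|f\|_2^2\sum_{\zeta\in S}\sum_{\xi,\xi'}F(\zeta+\xi')\overline{f(\xi')}\;\overline{F(\zeta+\xi)}f(\xi).
\]
Substitute $z=\zeta+\xi+\xi'$ and put $a_z(\xi)=F(z-\xi)f(\xi)$. The triple sum becomes
\[
\sum_z\sum_{\xi,\xi'}a_z(\xi)\overline{a_z(\xi')}\,1_S(z-\xi-\xi').
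\]
By the choice of $F$, each $a_z$ satisfies the hypothesis of Lemma \ref{lem:triple}. Also $\sum_\xi a_z(\xi)=F*f(z)$ and $\sum_z\|a_z\|_2^2=\|F\|_2^2\|f\|_2^2$. So the triple sum is at most
\[
\frac1q\|F*f\|_2^2+2q^{(d-2)/2}\|F\|_2^2\|f\|_2^2\le\Big(\frac1q\|\widehat f\|_\infty^2+2q^{(d-2)/2}\|f\|_2^2\Big)\|F\|_2^2 .
\]
Divide by $\|F\|_2^2$ and add the bounds for the two choices of $F$.
\end{proof}

\subsection{Removing the large values}

For $f$ supported on $S$, write $\mathcal Ef=q^{-(d-1)/2}\widehat f$, and put $\lambda=q^{-(d-2)/4}$. Plancherel's identity and Proposition \ref{prop:energy} give
\begin{equation}\label{eq:24}
\|\mathcal Ef\|_2^2=q\|f\|_2^2,\qquad\|\mathcal Ef\|_4^4\ll\big(\lambda^2\|f\|_2^2+\|\mathcal Ef\|_\infty^2\big)\|f\|_2^2 .
\end{equation}
The operator $\mathcal E\mathcal E^*$ is convolution with $K=q^{-(d-1)}\widehat{1_S}$. The standard bounds for Gauss, Kloosterman and Sali\'e sums (see \cite{IK}) give
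\[
\tfrac12\le K(0)\le2,\qquad|K(x)|\le2q^{-(d-1)/2}\quad(x\ne0).
\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\|f\|_2=1$ and $u=\mathcal Ef$. Since $|S|$ is comparable to $q^{d-1}$, we must show that $\|u\|_r\ll1$ for $r=2+4/d$, and that $\sum_G|u|^2\ll1+\lambda|G|^{1/2}$. For $q<16$ both follow from $\|u\|_2^2=q$, so assume $q\ge16$.

Let $X=\{x:|u(x)|>\lambda\}$, and put $c=u1_X$ and $w=u-c$. We claim that
\begin{equation}\label{eq:split}
\|c\|_2\ll1,\qquad\|w\|_4^4\ll\lambda^2.
\end{equation}
We have $\|c\|_2^2=(f,\mathcal E^*c)\le\|\mathcal E^*c\|_2$ and
\[
\|\mathcal E^*c\|_2^2=(c*K,c)\le\big(2+2|X|q^{-(d-1)/2}\big)\|c\|_2^2 .
\]
Since $|X|\le\lambda^{-2}\|c\|_2^2$, it follows that $\|c\|_2^2\le2+2q^{-1/2}\|c\|_2^2$. Hence $\|c\|_2\le2$, $|X|\le4\lambda^{-2}$ and $\|\mathcal E^*c\|_2\ll1$.

Put $e=K(0)^{-1}c*K-c$. The decay of $K$ gives
\[
\|e\|_\infty\ll q^{-(d-1)/2}|X|^{1/2}\|c\|_2\ll q^{-d/4},
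\]
and the first part of \eqref{eq:24} gives $\|e\|_2^2\ll q$. So $\|e\|_4^4\ll q^{1-d/2}=\lambda^2$. The function $f'=f-K(0)^{-1}\mathcal E^*c$ is supported on $S$, has $\|f'\|_2\ll1$, and satisfies $\mathcal Ef'=w-e$. As $\|w-e\|_\infty\ll\lambda$, the second part of \eqref{eq:24} gives $\|w-e\|_4^4\ll\lambda^2$. This proves \eqref{eq:split}.

The bound for $\sum_G|u|^2$ follows from \eqref{eq:split} and the Cauchy--Schwarz inequality. Finally, $\|c\|_r\le\|c\|_2\ll1$, and by H\"older's inequality
\[
\|w\|_r^r\le\big(\|w\|_2^2\big)^{1-2/d}\big(\|w\|_4^4\big)^{2/d}\ll q^{1-2/d}\,q^{-(d-2)/d}=1.\qedhere
\]
\end{proof}

\section{Proof of the projection theorem (Theorem \ref{thm:proj})}

We use \eqref{eq:local} in the following form: if $f$ is supported on $S$, then
\begin{equation}\label{eq:local2}
\sum_{x\in G}|\widehat f(x)|^2\ll q^{d-1}\kappa(G)\|f\|_2^2,\qquad\kappa(G):=1+q^{-(d-2)/4}|G|^{1/2}.
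\end{equation}

\begin{proof}[Proof of part 1]
For $V\in T_s(E)$, Plancherel's identity on $\F_q^d/V$ and the Cauchy--Schwarz inequality give
\[
\sum_{x\in V^\perp\setminus\{0\}}|\widehat{1_E}(x)|^2\ge q^{1-s}|E|^2-|E|^2\ge\tfrac12q^{1-s}|E|^2 .
\]
The sets $V^\perp\setminus\{0\}$ are disjoint, and their union $G$ has at most $q|T_s(E)|$ elements. By \eqref{eq:local2},
\[
|T_s(E)|\ll q^{d-2+s-a}\big(1+q^{-(d-4)/4}|T_s(E)|^{1/2}\big),
\]
which gives the stated bound.
\end{proof}

\begin{proof}[Proof of part 2]
We pass from distances to extension estimates as in \cite{CEHIK,Liu}. Let $G$ be the exceptional set, and let $\nu_y(t)$ be the number of $x\in E$ with $Q(x-y)=t$. Since $d$ is even, for $\xi\ne0$ we have
\[
\widehat{1_{S_t}}(\xi)=\pm q^{d/2-1}k(t,Q(\xi)),\qquad k(t,j):=\sum_{s\ne0}\chi\Big(-st-\frac{j}{4s}\Big),
\]
where the sign depends only on $Q$. Fourier inversion gives
\[
\nu_y(t)-\frac{|E||S_t|}{q^d}=\pm q^{d/2-1}\sum_{j\in\F_q}k(t,j)u_j(y),\qquad
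u_j(y):=q^{-d}\sum_{\substack{\xi\ne0\\Q(\xi)=j}}\overline{\widehat{1_E}(\xi)}\chi(B(y,\xi)).
\]
The matrix $(k(t,j))$ has norm at most $q$, by two applications of Plancherel's identity on $\F_q$. Also $k(t,0)=-1$ for $t\ne0$. Hence
\[
\sum_{y\in G}\sum_{t\ne0}\Big(\nu_y(t)-\frac{|E||S_t|}{q^d}\Big)^2\ll q^d\sum_{j\ne0}\sum_{y\in G}|u_j(y)|^2+q^{d-1}\|u_0\|_2^2\ll q^{d-1}\kappa(G)|E| .
\]
In the last step we used \eqref{eq:local2} for each $j\neq0$, together with $\|\widehat{1_E}\|_2^2=q^d|E|$. Each $y\in G$ contributes $\gg\epsilon|E|^2/q$ to the left side. So $\epsilon|G||E|\ll q^d\kappa(G)$, and the result follows.
\end{proof}

\section{Proof of the dot-product theorem (Theorem \ref{thm:dot})}

As in \cite{IRR,MPRRS}, we use the linear relation among three vectors of the plane. The new step is to count distinct incidences in the projective plane, and to control repetitions by M\"obius transformations. The incidence input is the following.

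\begin{theorem}[Lewko \cite{Lewko}; see also Miao--Xie \cite{MX}]\label{thm:ST}
For a set $P$ of points and a set $L$ of lines in $\F_p^2$,
\[
I(P,L)\ll(|P||L|)^{2/3}+|P|+|L|+\frac{|P||L|}p.
\]
\end{theorem}

The same bound holds in $\mathbb P^2(\F_p)$, since the line at infinity and its points add at most $|P|+|L|$ incidences. The next lemma is the analogue of a theorem of Solymosi and Tardos \cite{SolTar}, and the reduction to lines follows Warren and Wheeler \cite{WW}.

\begin{lemma}\label{lem:mob}
Let $\Omega\subset\mathbb P^1(\F_p)$ with $|\Omega|\le2\sqrt p$, and let $3\le k\le|\Omega|$. The number of $g\in\mathrm{PGL}_2(\F_p)$ with $|\Omega\cap g\Omega|\ge k$ is $\ll|\Omega|^6/k^5$.
\end{lemma}

\begin{proof}
Fix $a,b\in\Omega$, and change coordinates in the source and the target so that both become $\infty$. The graphs of the maps in question with $ga=b$ become lines. Each contains at least $k-1$ points of a grid of size at most $|\Omega|^2\le4p$. There are $\ll|\Omega|^4/k^3$ such lines, by Theorem \ref{thm:ST} for large $k$ and trivially for bounded $k$. Summing over $(a,b)$ counts each $g$ at least $k$ times.
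\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dot}]
Write $\omega(x,y)=\det(x,My)$ with $M$ invertible. Put $D=\omega(E,E)$ and $\Delta=|D|$. By dyadic pigeonholing, there is a set $E'\subset E\setminus\{0\}$ with exactly $m$ points on each of $n$ lines through the origin, where $N\ge nm\gtrsim N$. Let $F=ME'$, and let $\Theta$ and $\Theta'$ be the sets of directions of $E'$ and $F$.

Fix one of the $n$ lines. The form $\omega(x,\cdot)$ is nonzero on it for some $x\in E$, since otherwise $E$ would lie in that line and $D=\{0\}$. Hence $\Delta\ge m$, and we may assume that $n$ exceeds a large constant.

Next, choose one $x\in E'$ in each direction, and consider the $n\Delta$ lines $\det(x,\cdot)=c$ with $c\in D$. Each point of $F$ lies on $n$ of them, so Theorem \ref{thm:ST} gives $\Delta\gg\min\{nm^{1/2},p\}$. If $n\ge m$, this is at least $(nm)^{3/4}$ and we are done. So assume $n\le m$. In particular $n\le\sqrt p$.

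For a triple $\mathbf x=(x_1,x_2,x_3)$ of points of $E'$ with distinct directions, the map
\[
y\mapsto[\det(x_1,y):\det(x_2,y):\det(x_3,y)]
\]
is a bijection from $\mathbb P^1$ onto a line $\ell(\mathbf x)\subset\mathbb P^2$. Let $P(\mathbf x,\theta)$ be the image of $\theta\in\Theta'$, and let $\mathcal P$ be the set of all these points. Each of them has at least $m$ representatives in $D^3$, so
\begin{equation}\label{eq:P}
|\mathcal P|\le\Delta^3/m .
\end{equation}
The line $\ell(\mathbf x)$ determines, and is determined by, the linear relation among $x_1,x_2,x_3$. So $\ell(\mathbf x)=\ell(\mathbf x')$ if and only if $\mathbf x'=g\mathbf x$ for some $g\in\mathrm{GL}_2(\F_p)$. In that case, $P(\mathbf x,\theta)=P(\mathbf x',\theta')$ if and only if $\theta'=g\theta$.

By dyadic pigeonholing, there is a set $\mathcal L$ of $L$ lines, each coming from between $\mu$ and $2\mu$ triples, with $L\mu\gtrsim(nm)^3$. The line and the pair $x_1,x_2$ determine $x_3$, so $\mu\le(nm)^2$ and $L\gtrsim nm$. We claim that $I=I(\mathcal P,\mathcal L)$ satisfies
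\begin{equation}\label{eq:I}
I\ge nL\qquad\text{and}\qquad I\gtrsim n^2mL^{1/2}.
\end{equation}

The first bound is immediate. For the second, let $R$ count the pairs $(\mathbf x,\theta),(\mathbf x',\theta')$ that give the same line of $\mathcal L$ and the same point. Put $\Omega=\Theta\cup\Theta'$ and $k(g)=|\Omega\cap g\Omega|$. There are at most $4L\mu^2$ pairs $(\mathbf x,\mathbf x')$ with the same line in $\mathcal L$. A pair $(\mathbf x,g\mathbf x)$ has $k(g)\ge3$ and contributes at most $k(g)$ to $R$. A given class $g\in\mathrm{PGL}_2(\F_p)$ arises from at most $k(g)^3m^4$ pairs: there are at most $(k(g)m)^3$ choices for $\mathbf x$ and $m$ choices for $x_1'$, and these determine $\mathbf x'$. For any $\tau>0$, Lemma \ref{lem:mob} and a dyadic sum give
\[
R\ll\tau L\mu^2+m^4\sum_{k(g)>\max\{\tau,2\}}k(g)^4\ll\tau L\mu^2+\frac{m^4n^6}{\tau}.
\]
Optimizing in $\tau$ gives $R\ll L^{1/2}\mu m^2n^3$. By the Cauchy--Schwarz inequality, $I\ge(L\mu n)^2/R$, which proves \eqref{eq:I}.

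Now apply Theorem \ref{thm:ST} to $\mathcal P$ and $\mathcal L$. The term $L$ can be dropped, since $I\ge nL$ and $n$ is large. If $I\ll|\mathcal P|L/p$, then $|\mathcal P|\gg np$, and \eqref{eq:P} gives $\Delta\gtrsim(Np)^{1/3}$. If $I\ll|\mathcal P|$, then \eqref{eq:I} and $L\gtrsim nm\ge n^2$ give $|\mathcal P|\gtrsim n^3m$. So $\Delta^4\ge m\Delta^3\gtrsim(nm)^3$, which suffices. In the remaining case $|\mathcal P|\gg I^{3/2}/L$, and therefore
\begin{equation}\label{eq:two}
\frac{\Delta^3}{m}\gtrsim n^{3/2}L^{1/2}\qquad\text{and}\qquad\frac{\Delta^3}{m}\gtrsim n^3m^{3/2}L^{-1/4}.
\end{equation}
The geometric mean with weights $1/3$ and $2/3$ eliminates $L$ and gives $\Delta^3\gtrsim n^{5/2}m^2$. Hence $\Delta^7\ge m\Delta^6\gtrsim N^5$.

Finally, let $\omega$ be skew-symmetric. Then
\[
x_3=\frac{\omega(x_3,x_2)}{\omega(x_1,x_2)}\,x_1+\frac{\omega(x_1,x_3)}{\omega(x_1,x_2)}\,x_2 .
\]
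Moving $x_2$ along its line within $E'$ shows that the first coefficient is a ratio of two elements of $D$ in at least $m$ ways. Moving $x_1$ shows the same for the second. So each coefficient takes at most $\Delta^2/m$ values, and $L\le\Delta^4/m^2$. The second bound in \eqref{eq:two} now gives $\Delta^4\gtrsim(nm)^3\gtrsim N^3$.
\end{proof}

\end{document}
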